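\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}\newcommand{\sM}{\mathscr M}
\newcommand{\p}{\mathfrak p}\newcommand{\g}{\mathfrak g}\newcommand{\tT}{\mathtt T}
\newcommand{\bT}{\mathbf T}\newcommand{\bB}{\mathbf B}\newcommand{\bN}{\mathbf N}
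\newcommand{\bJ}{\mathbf J}\newcommand{\bL}{\mathbf L}\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\SO}{SO}

\begin{document}
\title[Exceptional zeros of adjoint $p$-adic $L$-functions]{Exceptional zeros of adjoint $p$-adic $L$-functions\\ in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Greenberg's exceptional zero formula for the adjoint of the Galois representation attached to a conjugate self-dual, regular algebraic cuspidal representation of $\GL_n$ over a CM field. We work at an odd prime of good ordinary reduction, under an irreducibility hypothesis. The rank, the weight and the tame level are arbitrary. A split prime above $p$ contributes $n$ exceptional zeros and an inert prime contributes $\lfloor n/2\rfloor$. The leading term is the complex adjoint value times a Jacobian determinant of $U_p$-eigenvalues. The proof uses two trace formulas. The first expresses the adjoint $p$-adic $L$-function as a limit of sums of Deligne--Ribet functions. The second computes the trace of a differential form on a Hida family, and expresses the Jacobian as a limit of the corresponding sums of Gross regulators. The Gross--Stark formula identifies the two.
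\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At an ordinary prime, the interpolation factor of an adjoint $L$-function vanishes, because Frobenius fixes part of a Cartan subalgebra. Greenberg \cite{Gre} conjectured that the first Taylor coefficient not forced to vanish is the complex value multiplied by an $\cL$-invariant. For an elliptic modular form, this invariant is essentially the logarithmic derivative of the unit root in the weight. The same derivative governs the values found by Gutierrez Terradillos, Omil-Pazos and Rivero at the Yoshida points of $\GSp_4\times\GL_2$ \cite{GOR}.

In higher rank a single prime contributes several zeros, and the expected invariant is the Jacobian determinant of all the $U_p$-eigenvalues. The vanishing Euler factors are constant along the Hida family, so the invariant cannot be recovered by differentiating them.

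We prove the conjectured formula for unitary groups of every rank. Instead of removing Euler factors, we write both sides of the formula as sums over maximal tori. For a torus, Greenberg's conjecture is the Gross--Stark formula, which is a theorem of Dasgupta, Kakde and Ventullo.

\subsection{The adjoint representation and its exceptional zero}
Let $F$ be a totally real field of degree $d$, and let $E/F$ be a CM extension with quadratic character $\eta$. Fix an odd prime $p$ and an isomorphism $\C\simeq\Qb$. Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n(\A_E)$, with $n\ge2$. Let $r:G_E\to\GL_n(\Qb)$ be its Galois representation, so that $r^c\simeq r^\vee(1-n)$. We assume:
\begin{itemize}
\item[(Ord)] $E/F$ and $\Pi$ are unramified above $p$, and $\Pi$ is ordinary there;
\item[(Irr)] the restriction of $r$ to $G_{E(\zeta_{p^\infty})}$ is irreducible.
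\end{itemize}
The adjoint representation is
\[
V=\As(r)(n-1)\otimes\eta^n ,
\]
where $\As$ is tensor induction to $G_F$. It is the extension of $\operatorname{ad}r$ on which complex conjugations have trace $-n$. Its $L$-function is the Asai $L$-function $L(s,\Pi,\As\otimes\eta^n)$, of degree $n^2$. We omit archimedean factors from global $L$-functions. The point $s=0$ is critical, and $L(0,V)$ is finite and nonzero.

For $\p\mid p$, the ordinary flag of $r$ determines a Borel subalgebra $V_\p^{\ge0}\subset V$ with nilradical $V_\p^+$ and quotient $V_\p^0$. The invariants of $V^0_\p$ have dimension
\[
e_\p=n\quad(\p\text{ split in }E),\qquad e_\p=\lfloor n/2\rfloor\quad(\p\text{ inert in }E).
\]
Put $e=\sum_\p e_\p$. For a totally even Hecke character $\chi$ of finite order, the modified $L$-function of Coates and Perrin-Riou \cite{CPR} is
\[
A(s,\chi)=L^{(p)}(s,V\otimes\chi)\prod_{\p\mid p}\gamma(s,V_\p^+\otimes\chi,\psi_\p)^{-1}.
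\]
Here $L^{(p)}$ omits the factors above $p$, and $\psi$ is a fixed additive character. The function $A(s,1)$ has a zero of order exactly $e$ at $s=0$. Removing the vanishing Euler factors leaves the nonzero number $\cE^*$ defined by
\[
\lim_{s\to0}(1-p^{-s})^{-e}A(s,1)=\cE^*L(0,V).
\]

\subsection{The leading term}
Put $\Gamma=1+p\Z_p$. We regard its characters of finite order as Hecke characters of $F$, through the map sending a uniformizer at $v\nmid p$ to $\langle q_v\rangle$. Let $\Lambda=\cO[\![\Gamma]\!]$, where $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$. For $\bL\in\Frac\Lambda$, write $\bL\langle s\rangle$ for its value at the character $x\mapsto x^{-s}$. Greenberg's invariant $\cL(V)$ is recalled in Section~\ref{ss:Linv}.

\begin{maintheorem}\label{thmA}
Assume \textup{(Ord)} and \textup{(Irr)}, and fix a period $\Omega\in\C^\times$. There is a unique $\bL\in\Frac\Lambda$ with $\bL(\chi)=A(0,\chi)/\Omega$ for all but finitely many characters $\chi$ of $\Gamma$ of finite order. The function $L_p(s,V)=\bL\langle s\rangle$ is analytic at $s=0$, and
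\[
L_p(s,V)=\cL(V)\,\cE^*\,\frac{L(0,V)}{\Omega}\,s^e+O(s^{e+1}).
\]
\end{maintheorem}

Thus $L_p(s,V)$ vanishes to order at least $e$, with equality exactly when $\cL(V)\ne0$. We do not prove that $\cL(V)\neq0$; its analogue for $n=1$ is Gross's conjecture on the order of vanishing. We also do not prove that $\bL$ is a measure. By uniqueness, any measure with the stated interpolation property equals $\bL$. The period plays no role in the proof, and we take $\Omega=1$ from now on.

\subsection{The Jacobian and Gross regulators}
A quadratic base change reduces Theorem~\ref{thmA} to the case where $\Pi$ descends to a definite unitary group with good reduction everywhere. Then $\Pi$ lies in a Hida family, and $\cL(V)$ is the Jacobian determinant of its $U_p$-eigenvalues in $e$ weight directions. The conjugacy classes in the trace formula are indexed by polynomials $a$, which define CM fields $K_a$ of degree $n$ over $E$. Each $K_a$ has a Gross regulator $\cL(K_a)$, which is again a determinant of size $e$.

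\begin{maintheorem}\label{thmB}
In this situation, let $\sum_a\mathsf w_m(a)$ be the geometric expansion of the trace of $U_p^m$ composed with a suitable Hecke operator that isolates $\Pi$ up to twist. As $m$ runs through the factorials, $\sum_a\mathsf w_m(a)$ has a nonzero $p$-adic limit, and
\[
\lim_m\sum_a\mathsf w_m(a)\,\cL(K_a)=\cL(V)\,\lim_m\sum_a\mathsf w_m(a).
\]
\end{maintheorem}

The precise statement is Theorem~\ref{thm:jac}. It does not follow by differentiating the usual trace formula, since the trace of $dU_1\wedge\dots\wedge dU_e$ is not a derivative of traces of functions. On the analytic side, a relative trace formula gives $L_p(s,V)$ as a limit of sums of Deligne--Ribet functions of the same fields $K_a$. Its coefficients at $s=0$ match the weights $\mathsf w_m(a)$, and Theorem~\ref{thmA} follows.

\subsection{Symplectic and orthogonal groups}
Allowing inert primes lets us separate the adjoint representations of the other classical groups. Let $\Pi_0$ be a self-dual, regular algebraic cuspidal representation of $\GL_n(\A_F)$, unramified and ordinary above $p$. Assume that its Galois representation $r_0$ is irreducible on $G_{F(\zeta_{p^\infty})}$. Put
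\[
(\g,\g')=\begin{cases}(\Sym^2r_0(n-1),\ \wedge^2r_0(n-1))&n\text{ even},\\ (\wedge^2r_0(n-1),\ \Sym^2r_0(n-1))&n\text{ odd},\end{cases}
\]
so that $\g$ is the adjoint representation on $\mathfrak{sp}_n$ or $\mathfrak{so}_n$. Choose $E$ inert at every $\p\mid p$, and ramified at some place where $r_0$ is unramified.

\begin{maincor}\label{corC}
The formula of Theorem~\ref{thmA} holds for $\g\oplus(\g'\otimes\eta)$. All its exceptional zeros come from $\g$, and its $\cL$-invariant is $\cL(\g)$. Suppose that $\g'\otimes\eta$ has a $p$-adic $L$-function in $\Frac\Lambda$, which is regular at $\chi=1$ and has the interpolation property there and at almost all $\chi$. Then $\g$ has a $p$-adic $L$-function, and it satisfies Greenberg's formula.
\end{maincor}

For $n=2$ the last hypothesis holds by Deligne--Ribet. For $n=4$, the representation $\g$ is the degree-ten adjoint of a form on $\GSp_4$, with a double zero at each $\p$. The hypothesis then concerns only the twisted standard $L$-function. Over $\Q$, such functions are constructed under various conditions in \cite{BS,ZLiu}.

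\subsection{Connection with other works}
For the adjoint of an elliptic modular form with good ordinary reduction, the formula is due to Dasgupta \cite{Das}, building on work of Hida and Citro. Rosso \cite{Ros}, Liu--Rosso \cite{LR} and Barrera Salazar--Graham--Williams \cite{BGW} treat simple zeros at primes of semistable reduction. Spiess \cite{Spi} and Barrera--Dimitrov--Jorza \cite{BDJ} treat central zeros of Hilbert modular forms, where each prime contributes at most one zero. We know of no earlier formula for $\Pi$ as above with $n\ge3$. Jacobian expressions for the algebraic invariant are due to Hida \cite{Hid} and, for Siegel--Hilbert forms, to Rosso \cite{Ros2}. Asai $p$-adic $L$-functions for $n=2$ are constructed in \cite{LW,Nam}. Wang \cite{Wan} interpolates the residue of the other Asai $L$-function in the weight direction.

Our relative trace formula is a twisted form of that of Jacquet--Zagier \cite{JZ}, and is related to the Fourier--Jacobi trace formula of Y.~Liu \cite{YLiu}. Lemma~\ref{lem:finite}(iii) is a group version of an identity of Xiao \cite{Xia}; see also \cite{LXZ}. Lemma~\ref{lem:open} is due to Li--Liu--Su--Sun \cite{LLSS} at split places, and the Asai case is treated in \cite{FA}. We include short proofs of both in the form we need. The archimedean test function follows ideas of Bergeron--Charollois--Garc\'ia \cite{BCG} and Mihatsch--Sankaran--Yang \cite{MSY}. Theorem~\ref{thmB} uses Ang\'eniol's trace for differential forms, and was suggested by Burghelea's description of the Hochschild homology of a group ring in terms of centralizers. Cup products of one-cocycles produce $\cL$-invariant determinants in a similar way in \cite{Spi}.

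\subsection{Organization of the paper}
Section~\ref{s:2} recalls the case of $\GL_1$ and defines $\cL(V)$. Section~\ref{s:3} contains the local calculations. Section~\ref{s:4} proves the relative trace formula and takes its $p$-adic limit. Section~\ref{s:5} proves Theorem~\ref{thmB}. Section~\ref{s:6} deduces Theorem~\ref{thmA} and Corollary~\ref{corC}.

\section{The $\GL_1$ case and the $\cL$-invariant}\label{s:2}

\subsection{Notation}
Write $\A=\A_F$, $G'=\operatorname{Res}_{E/F}\GL_n$, $H=\GL_n$ and $n_0=n(n-1)/2$. A bar denotes conjugation in $E/F$, and we fix $\tau\in E^\times$ with $\bar\tau=-\tau$. A subscript $p$ or $\infty$ denotes a product over the corresponding places. Characters are evaluated on matrices through the determinant, and $\chi_s=\chi|\cdot|^s$. Uniformizers correspond to geometric Frobenius elements. By \cite{Car}, $\Pi$ is tempered and $r$ satisfies local-global compatibility at all places.

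Let $\bB=\bT\bN$ be the upper triangular Borel subgroup of $G'_p$, with modulus character $\delta$ and opposite $\bB^-=\bT\bN^-$. Put $\sigma(g)=w_0\bar gw_0$, where $w_0$ is the antidiagonal permutation matrix. Then
\[
T=\{t\in\bT:t\sigma(t)=1\}
\]
is the diagonal torus of the quasi-split unitary group. The map $t\mapsto t/\sigma(t)$ sends $\bT$ onto $T$, and the maximal compact subgroup $\bT_0$ onto $T_0$. A diagonal element is \emph{dominant} if the simple roots have nonnegative valuation on it at every place, and \emph{strictly dominant} if these valuations are positive.

For each $\p$ choose a place of $E$ above it, and take the first $e_\p$ diagonal entries there. This gives $e$ coordinates on $T$. Composing with the norm to $\Q_p$, and then with $\log_p$ or $\operatorname{ord}_p$, defines
\[
\ell=(\ell_j):T\to\Z_p^e,\qquad o=(o_j):T\to\Z^e,\qquad\text{where }\log_pp=0 .
\]
The map $o$ identifies $T/T_0$ with a lattice of rank $e$.

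Let $\Xi$ be the irreducible algebraic representation of $G'$ such that $\Pi_\infty$ has the infinitesimal character of $\Xi^\vee$. Fix identifications $E_v=\C$ for $v\mid\infty$. Conjugate self-duality gives $\Xi=\End(W)$, with $g$ acting by $x\mapsto W(g)xW(\bar g)^{-1}$, where $W=\bigotimes_{v\mid\infty}W_v$ is a product of irreducible holomorphic representations. We also view $W$ as a representation of the unitary group, and write $\kappa:T\to\Qb^\times$ for its lowest weight. The trace of $W$ on an element with characteristic polynomial $a$ is denoted $\tr W(a)$.

The representation $\Pi_p$ is induced from a unitary unramified character $\mu=(\mu_1,\dots,\mu_n)$ of $\bT$. Ordinarity means that $\mu$ can be ordered so that
\begin{equation}\label{eq:ord}
t\longmapsto\kappa(t/\sigma(t))^{-1}\,\delta^{-1/2}\mu(t)\quad\text{takes values in }\cO^\times .
\end{equation}
At each place above $p$, the valuations of the $\mu_i(p)$ are then strictly increasing. Hence $\mu$ is regular and $\mu\circ\sigma=\mu^{-1}$.

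\subsection{The Gross--Stark formula}
Let $K$ be a CM field of degree $n$ over $E$, with maximal real subfield $K^+$, and let $\eta_K=\eta\circ N_{K^+/F}$. Suppose that $K\otimes\Q_p$, with its involution, is isomorphic to the algebra of diagonal matrices over $E\otimes\Q_p$ with the involution $\sigma$. The torus $K^1$ of elements of norm one then becomes $T$ at $p$. Moreover $L^{(p)}(s,\eta_K)=\cE_0(s)L(s,\eta_K)$, where
\[
\cE_0(s)=\prod_{\p\mid p}(1-q_\p^{-s})^{e_\p}(1+q_\p^{-s})^{n-e_\p},\qquad
\cE_0^*=\lim_{s\to0}(1-p^{-s})^{-e}\cE_0(s).
\]
The $p$-units of $K^1$ have rank $e$, and there is a unique matrix $R_K$ with $\ell(u)=R_K\,o(u)$ for all of them. The Gross regulator is $\cL(K)=\det(-R_K)$.

\begin{theorem}\label{thm:GS}
Let $\xi$ be a totally even character of $F$ of finite order.
\begin{enumerate}
\item[(i)] There is $\mathbf D_{K,\xi}\in\Frac\Lambda$ whose value at each $\chi$ of finite order is $L^{(p)}(0,\eta\xi\chi\circ N_{K^+/F})$. Let $c>1$ be an integer congruent to $1$ modulo $p$ and modulo the conductor of $\eta\xi$, and put $\mathbf h=1-c^{nd}[c^{nd}]\in\Lambda$. Then $\mathbf h\,\mathbf D_{K,\xi}\in\Lambda$.
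\item[(ii)] One has $\mathbf D_{K,1}\langle s\rangle=\cL(K)\,\cE_0^*\,L(0,\eta_K)\,s^e+O(s^{e+1})$.
\end{enumerate}
\end{theorem}

Part (i) is due to Deligne and Ribet \cite{DR}. Note that $\mathbf h$ is independent of $K$ and vanishes at no character of finite order. Part (ii) is \cite[Theorem 1]{DKV}, together with the lower bound for the order of vanishing recalled in the introduction of that paper. We have moved the residue degrees from the regulator to $\cE_0^*$.

\subsection{Greenberg's invariant}\label{ss:Linv}
Local class field theory and the map $t\mapsto t/\sigma(t)$ identify $\bigoplus_\p H^1(F_\p,V^0_\p)$ with $\Hom_{\rm cont}(T,\Qb)$. The map $H^1(F_\p,V_\p^{\ge0})\to H^1(F_\p,V)$ is injective. Call a class $x\in H^1(F,V)$ \emph{nearly ordinary} if it lies in the image of this map for all $\p$. It then defines a homomorphism $x_T:T\to\Qb$.

\begin{lemma}\label{lem:selmer}
If $x$ is nearly ordinary and $x_T$ vanishes on $T_0$, then $x=0$.
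\end{lemma}
\begin{proof}
Since $V$ is pure of weight zero, $H^1(F_v,V)=H^1_f(F_v,V)$ for $v\nmid p$. Purity and the Hodge--Tate weights give $H^1(F_\p,V_\p^+)=H^1_f(F_\p,V^+_\p)$. The map $H^1_f(F_\p,V_\p^{\ge0})\to H^1_f(F_\p,V^0_\p)$ is onto, and its target consists of the unramified classes. Hence $x\in H^1_f(F,V)$. This group vanishes under (Irr), by Thorne's theorem \cite{Tho}.
\end{proof}

Let $\mathcal H$ be the space of nearly ordinary classes with $x_T$ in the span of the $\ell_j$ and $o_j$. The coefficients of the $\ell_j$ define an injection $\mathcal H\to\Qb^e$. It is bijective; we will recover this from the Hida family. Thus there is a unique matrix $\mathsf M$ such that the homomorphisms
\begin{equation}\label{eq:M}
\ell_j+\sum_i\mathsf M_{ji}\,o_i\qquad(1\le j\le e)
\end{equation}
come from classes in $\mathcal H$. Greenberg's invariant is $\cL(V)=\det\mathsf M$; compare \cite{Gre} and \cite[\S1.2]{DKV}. For $n=1$, global reciprocity gives $\mathsf M=-R_E$, so the signs agree with Theorem~\ref{thm:GS}.

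\section{Local integrals and test vectors}\label{s:3}

\subsection{Orbital integrals and zeta integrals}
The map $g\mapsto\gamma=g\bar g^{-1}$ identifies $G'/H$ with $S=\{\gamma:\gamma\bar\gamma=1\}$, over $F$ and over each $F_v$. Suppose that the characteristic polynomial $a$ of $\gamma$ is separable. The algebra $K_a=E[X]/(a)$ has an involution which extends conjugation and inverts $X$. Its fixed algebra $K_a^+$ satisfies $K_a=K_a^+\otimes E$, and $K_a^{+\times}$ is the centralizer of $\gamma$ in $H$. The group $H$ acts simply transitively on the pairs $(\gamma,u)$ with polynomial $a$, where $u\in F^n$ is a cyclic row vector. For such a pair,
\[
\Delta(g,u)=\tau^{-n_0}\det(\bar g)^{n-1}\det(u,u\gamma,\dots,u\gamma^{n-1})
\]
lies in $F^\times$.

Let $\sM_v$ be the space of functions $f(g)=\int_{H_v}\tilde f(gh)\eta^{n-1}(h)\,dh$, for $\tilde f$ in the Schwartz space $\cS(G'_v)$. The group $G'_v$ acts on it by left translation. A \emph{datum} is an element $\Psi\in\sM_v\otimes\cS(F_v^n)$. At finite places the integral points of each group have volume one, and their characteristic functions define the \emph{unit datum}. Put
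\[
O_a(\Psi,\chi_s)=\eta(\Delta(g,u))\int_{H_v}\Psi(h^{-1}g,uh)\,\eta^n\chi_s(h)\,dh .
\]
Changing the base point $(g,u)$ multiplies this by $\chi_s(b)$ for some $b\in F_v^\times$. The orbit of $\gamma$ is closed, so $O_a$ is a Tate integral on $K_{a,v}^+$ for the character $\eta\chi_s\circ N$. Dividing by its $L$-factor gives an entire function $O_a^\natural(\Psi,\chi_s)$. We write $O^*_a(\Psi)$ for its value at $\chi=1$, $s=0$, which does not depend on the base point.

For a vector $\phi$ in a generic representation of $G'_v$, with Whittaker function $\cW_\phi$, the Asai integral is
\[
Z(\phi,\Phi,\chi_s)=\int_{N_H\backslash H_v}\cW_\phi(h)\,\Phi(u_nh)\,\chi_s(h)\,dh,\qquad u_n=(0,\dots,0,1).
\]
Here $N_H$ is the upper unipotent subgroup of $H_v$, and the Whittaker character is trivial on it. We use the following facts for tempered representations, from \cite[Theorem 1]{BP1} and the Rankin--Selberg theory \cite{JPSS}. The quotient of $Z$ by the Asai $L$-factor is entire. It is nonzero at any given $s$ for suitable vectors, and it is constant for unramified data. The functional equation holds with the Asai $\gamma$-factor, up to a factor $c\chi_s(b)$ with $c$ and $b$ independent of $\chi_s$.

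The function $L(s,\Pi,\As\otimes\eta^{n-1})$ has a pole at $s=1$, while $L(1,V)$ is finite and nonzero; see \cite{GHL}. So $\Pi$ has a nonzero period over $H$ against $\eta^{n-1}$, and any cuspidal representation with this property is conjugate self-dual \cite{Fli}. For $f\in\sM=\bigotimes'\sM_v$, put
\[
\Theta_f(x)=\sum_{g\in G'(F)/H(F)}f(x^{-1}g),
\]
and let $\beta(f)$ be its projection to $\Pi$. The map $\beta$ is equivariant and is adjoint to the period, so it is nonzero. By \cite[Proposition 3.2]{Zha}, it is a product of local maps $\beta_v:\sM_v\to\Pi_v$, each determined up to a scalar by $\Pi_v$. We set
\[
Z_v(f\otimes\Phi,\chi_s)=Z(\beta_v(f),\Phi,\eta^n\chi_s),\qquad Z_v^\natural=Z_v/L_v(s,V\otimes\chi).
\]
For $v\mid\infty$, the factor $L_v(s,V)$ is finite at $s=0$, so $Z_v(\Psi,|\cdot|^s)$ is holomorphic there.

If $v=w\bar w$ is split and finite, then $\sM_v=\cS(\GL_n(E_w))$. At $s=1$ the Rankin--Selberg integral is a multiple of the invariant pairing times $\int\Phi$. The functional equation therefore gives
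\begin{equation}\label{eq:splitZ}
Z_v^\natural(f\otimes\Phi,1)=c\,\Phi(0)\tr\Pi_w(f),\qquad c\ne0 .
\end{equation}

\subsection{Finite places away from $p$}
For $v$ unramified in $E$, let $G_v$ be the unramified unitary group. We write $\SO_a(f)$ for the sum of the orbital integrals of $f\in\cS(G_v)$ over the classes with polynomial $a$. The maximal compact subgroup of the centralizer has volume one.

\begin{lemma}\label{lem:finite}
Let $v\nmid p$ be a finite place, and fix $\xi$ of order at most two.
\begin{enumerate}
\item[(i)] For a fixed datum $\Psi$ and unramified $\chi$, the function $O^\natural_a(\Psi,\xi\chi)$ is a Laurent polynomial in $\chi(\varpi_v)$. Its coefficients are $p$-adically bounded, uniformly in $a$ and the base point. For the unit datum, with $\eta\xi$ unramified, they are integers.
\item[(ii)] If $v$ is split, then $O_a^*(f\otimes\Phi)=\Phi(0)\SO_a(f)$.
\item[(iii)] If $v\nmid2$ is inert and $q_v>n$, the unit datum satisfies $O_a^*=\pm\SO_a(1_{G(\cO_v)})$. The sign is independent of $a$, and is $+$ if $\tau$ is a unit.
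\end{enumerate}
\end{lemma}
\begin{proof}
The integrand of $O_a$ takes values in a fixed finite set, apart from the factor $\chi(h)$, and it is right invariant under a fixed compact open subgroup. So the Laurent coefficients of $O_a$ lie in a fixed finitely generated $\Z$-module. The inverse $L$-factor has integer coefficients, which proves (i). Part (ii) holds because a normalized Tate integral for the trivial character has value $\Phi(0)$ at $s=0$.

For (iii), work over $F_v$ and drop the index $a$. Both sides vanish unless $a$ is integral. Put $R=\cO_{E_v}[\gamma]\cap K^+$. Since $q_v>n$, there is $\zeta\in E_v$ of norm one with $a(\zeta)$ a unit. A suitable multiple of $(\zeta+\gamma)/(\zeta-\gamma)$ then generates $R$ over $\cO_v$. For an $R$-stable lattice $L\subset K^+$, let $i(L)$ be its length relative to $R$, and let $L^\vee$ be its dual for the trace form. Unwinding the definitions gives
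\[
O_a(|\cdot|^s)=\pm\sum_{L\ni1}(-1)^{i(L)}q_v^{-s\,i(L)} .
\]
For $b\in K^{+\times}$, let $\mathcal N_b$ be the set of $\gamma$-stable lattices in $K$ which are self-dual for the form $\tr(bx\bar y)$. The Jacquet--Rallis fundamental lemma \cite{Yun,BP2}, in its lattice form, states that
\[
\sum_{L\ni1,\ L^\vee\ni b}(-1)^{i(L)}=\#\{L'\in\mathcal N_b:1\in L'\}.
\]
Integrate this against $|b|^sd^\times b$, divide by $\zeta_K(s)=\zeta_{K^+}(s)L(s,\eta_K)$, and let $s\to0$.

On the left, $\int_{L^\vee}|b|^sd^\times b=q_v^{-s\,i(L)}\zeta_{K^+}(s)g_L(s)$. Here $g_L(0)=1$, and $g_L$ depends only on the class of $L$ modulo $K^{+\times}$. Each of the finitely many classes contributes a Tate integral for $\eta_K$, so the limit is $\pm O_a^*$.

On the right, write $b=b_0y\bar y$, with $b_0$ running through $K^{+\times}/NK^\times$. The integral becomes
\[
\sum_{b_0}|b_0|^s\sum_{L'\in\mathcal N_{b_0}/K^1}\vol(\operatorname{Stab}L')^{-1}\int_{L'}|y|_K^s\,d^\times y .
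\]
The limit is $\sum_{b_0}\sum_{L'}\vol(\operatorname{Stab}L')^{-1}$, which is $\SO_a(1_{G(\cO_v)})$.
\end{proof}

\subsection{Archimedean places}
By a \emph{multiplier} $\varphi$ we mean a continuous endomorphism of $\cS(G'_\infty)$ which commutes with left and right convolution. We require that it act on each irreducible admissible representation $\pi$ by a scalar $\varphi(\pi)$ depending only on the infinitesimal character. It then acts on every smooth Fr\'echet representation of moderate growth, by $\varphi(f\cdot x)=(\varphi\star f)\cdot x$. In particular it acts on $\sM_\infty$.

\begin{prop}\label{prop:arch}
For each $v\mid\infty$ there is a datum $\Psi_v$, depending only on $W_v$ and finite under $\mathrm U(n)$, with the following property. Put $\Psi_\infty=\bigotimes\Psi_v$. There is $c\ne0$ such that, for every multiplier $\varphi$ and every separable $a$,
\[
O_a^*(\varphi\star\Psi_\infty)=\begin{cases}c\,\varphi(\Pi_\infty)\tr W(a)&\text{if }K_a^+\text{ is totally real},\\0&\text{otherwise.}\end{cases}
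\]
\end{prop}
\begin{proof}
\emph{Construction.} Fix $v$. Let $X=G'_v/\mathrm U(n)$, with base point $x_0$, and let $X_H=H_v/\mathrm O(n)\subset X$. The exponential map identifies $X$ with the normal bundle of $X_H$. This bundle has fibre $i\wedge^2\R^n$, so its rank is $n_0$ and its orientation character is $\eta^{n-1}$. Let $\theta$ be its Mathai--Quillen Thom form \cite{MQ}, in the version supported within distance $\epsilon$ of $X_H$. It is closed, and $h_*\theta=\eta^{n-1}(h)\theta$. Hence
\[
\mathbf x(g)=(g_*\theta)_{x_0}\otimes W_v(g\bar g^{-1})
\]
is a cocycle in $C^{n_0}(\g'_v,\mathrm U(n);\sM_v\otimes\Xi_v)$, where $\g'_v$ is the Lie algebra of $G'_v$. Its class does not depend on $\epsilon$.

The bundle $X_H\times\R^n$ has a tautological metric, and hence also a Thom form with compact support in the fibres. Pulling it back by the constant sections gives closed $n$-forms $\vartheta(u)$ on $X_H$. These define a cocycle $\mathbf y\in C^n(\mathfrak h_v,\mathrm{SO}(n);\cS(\R^n))$. Restrict $\mathbf x$ to $\mathfrak h_v$, take its cup product with $\mathbf y$, and apply $\tr:\Xi_v\to\C$. The result has degree $n_0+n=\dim X_H$, so it is a single datum $\Psi_v$.

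\emph{Invariance.} For $Y\in\mathfrak h_v$ we have $O_a(Y\Psi,|\cdot|^s)=\pm s\tr(Y)O_a(\Psi,|\cdot|^s)$. So $O_a^*$ kills the coboundaries of top degree, and $O_a^*(\Psi_\infty)$ depends only on the class of the product of the cocycles $\mathbf x$.

We claim that $\varphi$ acts on $H^i(\mathscr N):=H^i(\g'_\infty,\mathrm U(n)^d;\mathscr N\otimes\Xi)$ by $\varphi(\Xi^\vee)=\varphi(\Pi_\infty)$, for every smooth Fr\'echet representation $\mathscr N$ of moderate growth. Consider the surjection $\mathscr P=\cS(G'_\infty)\widehat\otimes\mathscr N\to\mathscr N$, with kernel $\mathscr N_1$. The complex computing $H^\bullet(\mathscr P)$ is the de Rham complex of Schwartz forms on the symmetric space, with values in $\mathscr N\otimes\Xi$. This space is Nash diffeomorphic to a Euclidean space. So $H^i(\mathscr P)$ vanishes below the top degree, and in the top degree integration identifies it with $\mathscr N\otimes\Xi$. There $\varphi$ acts by $\varphi(\Xi^\vee)$. In the top degree $H^i(\mathscr N)$ is a quotient of $H^i(\mathscr P)$, and below it $H^i(\mathscr N)$ embeds in $H^{i+1}(\mathscr N_1)$. The claim follows by descending induction. We may therefore take $\varphi=1$, and work at one place with $\epsilon$ as small as we like.

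\emph{Evaluation.} The orientation character of $X_H$ is $\eta^{n+1}$. Hence, for a constant $c_1\neq0$,
\[
O_a(\Psi_v,|\cdot|^s)=c_1\,\eta(\Delta(g,u))\tr W_v(a)\int_{X_H}|\det|^s\,g_*\theta\wedge\vartheta(u).
\]
If $a$ has a root off the unit circle, the orbit of $\gamma$ misses the support of $\mathbf x$ for small $\epsilon$, and the integral vanishes.

Otherwise $K_{a,v}^+=\R^n$, and we take $g=\diag(e^{i\phi_1},\dots,e^{i\phi_n})$ and $u=(1,\dots,1)$. Then $X_H\cap gX_H=Dx_0$, where $D$ is the group of positive diagonal matrices. At $x_0$, the map from off-diagonal symmetric matrices to the normal space of $gX_H$ has determinant $\prod_{j<l}\sin(\phi_l-\phi_j)$, which is nonzero. So the intersection is transversal, and this product gives its orientation. On the other hand,
\[
\Delta(g,u)=(2i/\tau)^{n_0}\prod_{j<l}\sin(\phi_l-\phi_j),
\]
so the two signs cancel, up to a constant.

Translating by the diagonal sign matrices $\varepsilon$ does not change the orbital integral. We may thus replace $\vartheta(u)$ by $\vartheta^-(u)=2^{-n}\sum_\varepsilon\eta(\varepsilon)\vartheta(u\varepsilon)$. This form is odd in each coordinate of $u$, so it decays exponentially along $D$, uniformly on compact subsets of $D\backslash X_H$. The integral then converges at $s=0$, where the $L$-factor equals $1$. Letting $\epsilon\to0$, it becomes $\int_{Dx_0}\vartheta^-(u)$, with the above orientation. The metric connection is flat along $Dx_0$, so $\int_{Dx_0}\vartheta(u\varepsilon)$ is the integral of a rotation-invariant form of mass one over an orthant, with sign $\pm\eta(\varepsilon)$. Therefore $\int_{Dx_0}\vartheta^-(u)=\pm2^{-n}$, with a sign independent of $a$.
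\end{proof}

\subsection{Places above $p$}
We first compare the Asai integral with an integral over an open orbit. Write $\doteq$ for equality up to a factor $c\chi(b)$, where $c\neq0$ and $b$ are independent of the quasi-character $\chi$ and of the vectors. For a Weil representation $\rho$, put $\gamma(\rho)=\gamma(0,\rho,\psi)$.

For this lemma, fix $\p$ and let $\mu$ be any unitary character of the diagonal torus of $G'_\p$. Let $I(\mu)$ be its normalized induction from the lower triangular Borel subgroup. Let $\As^+\!\mu\subset\As\mu$ be the sum of the lines $\mu_i\otimes\bar\mu_j$ with $i+j\le n$, where $\bar\mu_j$ is the Galois conjugate of $\mu_j$. The group $H_\p$ has one open orbit on the product of the flag variety of $G'_\p$ with $F_\p^n$, and its stabilizers are trivial. Fix a point of this orbit, represented by $(x,u)$.

\begin{lemma}\label{lem:open}
Suppose that $\phi\otimes\Phi\in I(\mu)\otimes\cS(F_\p^n)$ has compact support in the open orbit, and put $Y(\phi,\Phi,\chi)=\int_{H_\p}\phi(xh)\Phi(uh)\chi(h)\,dh$. Then
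\[
Y(\phi,\Phi,\chi)\doteq\gamma(\chi\otimes\As^+\!\mu)\,Z(\phi,\Phi,\chi).
\]
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Take $u=u_n$, with stabilizer $P\subset H_\p$. Both sides are integrals over $P\backslash H_\p$ against $\Phi$. It suffices to compare the inner integrals
\[
Z_P=\int_{N_{n-1}\backslash\GL_{n-1}(F_\p)}\cW_\phi(g)\chi(g)|g|^{-1}dg,\qquad Y_P=\int_P\phi(xg)\chi(g)|g|^{-1}d_rg,
\]
for $\phi$ compactly supported in the open $P$-orbit.

Put $\mu'=(\mu_1,\dots,\mu_{n-1})$. For a column $y\in E_\p^{n-1}$, let $\mathbf n(y)$ be the unipotent matrix with last column $(y,1)$. By induction in stages, $\phi(\mathbf n(y))$ is a compactly supported function of $y$ with values in $I(\mu')$. Define
\[
\phi^\flat(z)=\int_{F_\p^{n-1}}\phi(\mathbf n(y+\tau z))\,dy,\qquad\phi^\flat\in I(\mu')\otimes\cS(F_\p^{n-1}).
\]
For $g\in\GL_{n-1}(F_\p)$, the Jacquet integral gives
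\[
\cW_\phi(g)=|g|\int_{F_\p^{n-1}}\cW_{\phi^\flat(z)}(g)\,\psi^{-1}(u_{n-1}gz)\,dz .
\]
Thus $Z_P$ is the Asai integral in rank $n-1$ of the Fourier transform of $\phi^\flat$.

Let $\tilde\phi^\flat$ be obtained from $\phi^\flat$ by $g\mapsto w_0{}^tg^{-1}$ in the first factor. That factor then lies in $I(\tilde\mu')$, where $\tilde\mu'=(\mu_{n-1}^{-1},\dots,\mu_1^{-1})$. The functional equation gives
\[
Z_P\doteq\gamma(\chi\otimes\As\mu')^{-1}Z(\tilde\phi^\flat,\chi^{-1}|\cdot|).
\]
On the other hand, write $x=x'\mathbf n(\tau z_0)$ with $x'\in\GL_{n-1}(E_\p)$. Integrating first over the unipotent radical of $P$, we get
\[
Y_P\doteq\int_{\GL_{n-1}(F_\p)}\phi^\flat(g^{-1}z_0)(x'g)\,\chi(g)|g|^{-1}dg\doteq Y(\tilde\phi^\flat,\chi^{-1}|\cdot|),
\]
and $\tilde\phi^\flat$ has compact support in the open orbit. By induction,
\[
Y_P\doteq\gamma(\chi\otimes\As\mu')\,\gamma(\chi^{-1}|\cdot|\otimes\As^+\!\tilde\mu')\,Z_P .
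\]
The dual of $\As^+\!\tilde\mu'$ is the part of $\As\mu'$ with $i+j>n$. Since $\gamma(\rho)\gamma(\rho^\vee|\cdot|)=\pm1$, the product of the two factors is $\gamma(\chi\otimes\As^+\!\mu)$, up to $\doteq$.
\end{proof}

For the character $\mu$ of \eqref{eq:ord}, the representation $\eta^n\otimes\As^+\!\mu$ is the Weil representation of $V_\p^+$.

We now choose the data at $p$. As $E/F$ is unramified there, an integral change of basis turns conjugation into $\sigma$. Then $H_p$ is the fixed group of $\sigma$, and $F_p^n$ is the space of $u$ with $\bar u=uw_0$. Put
\[
u_0=(1,\dots,1),\qquad t=\diag(p^{2n-2},\dots,p^2,1),\qquad\gamma_*=t/\sigma(t).
\]
For $k\ge1$, let $\bJ_k\subset G'_p$ be the group of integral elements which are diagonal modulo $p^k$. Let $H_k\subset H_p$ be the principal congruence subgroup of level $p^k$. Since $\sigma(\bB)=\bB^-$, we have
\begin{equation}\label{eq:JH}
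\bJ_k=(\bJ_k\cap\bB)H_k=(\bJ_k\cap\bB^-)H_k .
\end{equation}
Let $f_{k,m}\in\sM_p$ be supported on $\bJ_kt^mH_p$, with $f_{k,m}(jt^mh)=\eta^{n-1}(h)$. Put
\[
\Phi_k=\vol(H_k)^{-1}1_{u_0H_k},\qquad\Psi_{k,m}=f_{k,m}\otimes\Phi_k .
\]
Let $\mathcal A_m$ be the set of characteristic polynomials of elements of $\gamma_*^mT_0$. For $m\ge1$, each $a\in\mathcal A_m$ comes from a unique $\gamma_a\in\gamma_*^mT_0$.

\begin{lemma}\label{lem:conj}
Let $J$ be a compact open subgroup of $G'_p$, or of the quasi-split unitary group, with an Iwahori factorization. Suppose that $J$ contains the compact diagonal torus $D_0$, and let $\gamma$ be strictly dominant. Then $(j,\gamma')\mapsto j\gamma'j^{-1}$ is a bijection $J/D_0\times\gamma D_0\to J\gamma J$.
\end{lemma}
\begin{proof}
The elements of $\gamma D_0$ are regular and pairwise nonconjugate, so the map is injective. Its Jacobian has constant absolute value $[J\gamma J:J]$. Hence the image is a compact open subset of full measure.
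\end{proof}

\begin{prop}\label{prop:p}
Let $\chi$ be a character of $F_p^\times$ whose conductor divides $p^k$, and let $m\ge1$.
\begin{enumerate}
\item[(i)] The integral $O_a(\Psi_{k,m},\chi_s)$ vanishes unless $a\in\mathcal A_m$, and then it equals $\pm\chi_s(b)$. The sign is independent of $a,k,m$, and $b$ depends only on the base point.
\item[(ii)] For $m$ large, $\kappa(\gamma_*)^{-m}\beta_p(f_{k,m})=\sum_i\alpha_i^m\phi_i$ with $\phi_i\in\Pi_p$. Here $\alpha_1$ is a $p$-adic unit and the other $\alpha_i$ have positive valuation. Moreover,
\[
Z(\phi_1,\Phi_k,\eta^n\chi_s)=C\,\chi_s(b_0)\prod_{\p\mid p}\gamma(s,V_\p^+\otimes\chi,\psi_\p)^{-1},
\]
where $C\ne0$ and $b_0$ are independent of $k$, $\chi$ and $s$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\bJ=\bJ_k$. The image of $\bJ t^mH_p$ in $S$ lies in $\bJ\gamma_*^m\bJ$. Apply the uniqueness in Lemma~\ref{lem:conj} to an element $\gamma=\sigma(\gamma)^{-1}$ of this image. It gives $\gamma=j\gamma'j^{-1}$ with $\gamma'\in\gamma_*^mT_0$ and $j^{-1}\sigma(j)\in\bT_0$. By Hilbert's Theorem~90 we may take $j\in H_k$. Conversely, all such elements lie in the image. So only $a\in\mathcal A_m$ contribute, and we take the base point $(t^mt_0,u_0)$ with $t_0\in\bT_0$. The support of $f_{k,m}$ forces $h\in(\bT\cap H_p)H_k$, and that of $\Phi_k$ then forces $h\in H_k$. The sign $\eta(\Delta)$ is constant because the entries of $t$ have distinct even valuations. This proves (i).

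Let $U=[\bJ t\bJ]$. By \eqref{eq:JH}, $\bJ t^m\bJ H_p=\bJ t^mH_p$. An element of $H_p\cap t^{-m}\bJ t^m\bJ$ lies in $\bN\bJ$, hence also in $\bN^-\bJ$, hence in $\bJ$. It follows that $f_{k,m}=U^mf_{k,0}$. The nonzero eigenvalues of $U$ on $\Pi_p^\bJ$ are the values at $t$ of $\delta^{-1/2}\mu^w$, for $w$ in the Weyl group. The operator is semisimple away from its nilpotent part, since $\mu$ is regular. By \eqref{eq:ord}, the eigenvalue for $w=1$ becomes a unit after division by $\kappa(\gamma_*)$, and all the others have larger valuation.

In $\Pi_p=\Ind_{\bB^-}\mu$, the eigenline for $w=1$ is spanned by the $\bJ$-invariant function $\phi$ with support $\bB^-\bJ$ and $\phi(1)=1$. The dual eigenline in $\Pi_p^\vee=\Ind_\bB\mu^{-1}$ is spanned by the analogous function $\phi^\vee$ supported on $\bB\bJ$. So $\phi_1$ is a multiple of $\phi$. It is nonzero provided that the period functional on $\Pi_p^\vee$, adjoint to $\beta_p$, is nonzero on $\phi^\vee$.

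Consider the $H_p$-orbit of a Borel subgroup which is in relative position $w$ with its conjugate. Such a Borel subgroup contains a $\sigma$-stable maximal torus. If the orbit supports an $\eta^{n-1}$-equivariant functional, the unitary character $\mu$ must be trivial on the norms from this torus. This means that $\bar\mu_i=\mu_{w(i)}^{-1}$ for all $i$, and regularity forces $w=w_0$. Hence the period is nonzero on functions supported in the open orbit $\bB H_p$, where it is given by integration. By \eqref{eq:JH} it is nonzero on $\phi^\vee$.

The pair $(\bB^-,u_0)$ lies in the open orbit of Lemma~\ref{lem:open}, and $Y(\phi,\Phi_k,\eta^n\chi_s)=1$ by the support argument used for (i). This gives the formula in (ii), with a constant that might depend on $k$. Finally, the data $\Psi_{k,m}$ are supported in the open set of cyclic pairs with separable polynomial, which is a principal $H_p$-bundle. On this set an equivariant functional depends only on the orbital integrals. So $Z_p(\Psi_{k,m},|\cdot|^s)$ is independent of $k$, by (i). Comparing the coefficients of $\alpha_1^m$ shows that $C$ is independent of $k$.
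\end{proof}

\section{The relative trace formula}\label{s:4}

In this section $\xi$ is either trivial or a totally even quadratic character ramified at every $\p\mid p$. The second case is needed for the base change in Section~\ref{s:6}.

\subsection{An auxiliary place}
Let $\Sigma$ be a finite set of places of $F$ containing those above $p\infty$. We assume that outside $\Sigma$ the objects $E,\Pi,\xi,\psi$ are unramified, $\tau$ is a unit, and $\beta_v$ is nonzero on the unit function. We also assume that the primes of $E$ above $\Sigma$ generate the class group. Let $\Sigma_0$ be the set of finite places of $\Sigma$ not above $p$.

Choose a prime $w$ of $E$, of degree one and unramified over $\Q$, and of odd residue characteristic. We require that it split completely in $E(\zeta_n,\sqrt[n]{\cO_{E,\Sigma}^\times})$, and that the place $v_0$ below it satisfy $v_0\notin\Sigma$ and $\xi_{v_0}=1$. A character of order $n$ of the residue field at $w$ is trivial on the $\Sigma$-units. It therefore extends to a Hecke character $\nu$ of $E$, of order $n$, which is trivial above $\Sigma$ and ramified only at $w$. Put $\omega=\nu/\nu^c$, and fix a unit $z\in E_w^\times$ with $\nu_w(z)$ of order $n$. Let $E_\nu$ be the extension of $E$ cut out by $\nu$ and $\nu^c$. Let $\tT$ be the set of places outside $\Sigma$ which split completely in $E_\nu/F$.

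\begin{lemma}\label{lem:aux}
\begin{enumerate}
\item[(i)] Let $a\in E[X]$ be monic of degree $n$, and integral with unit constant term outside $\Sigma\cup\tT$. If $a\equiv(X-z)^n\pmod w$, then $a$ is irreducible.
\item[(ii)] Let $\Pi'$ be an isobaric sum of cuspidal representations which agrees with $\Pi$ at almost all places in $\tT$. Then $\Pi'$ is a twist of $\Pi$ by a character of $\Gal(E_\nu/E)$. If $\Pi'$ is conjugate self-dual, this character is a power of $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b\in E^\times$ be the product of the roots of a factor of degree $i$. It is a unit outside $\Sigma\cup\tT$, so $1=\nu(b)=\nu_w(z)^i$. Hence $n\mid i$, which proves (i).

In (ii), the cuspidal constituents of $\Pi'$ are unitary because $\Pi$ is tempered. Consider the product of the quotients $L(s,\Pi'\times\Pi^\vee\otimes\rho)/L(s,\Pi\times\Pi^\vee\otimes\rho)$ over the characters $\rho$ of $\Gal(E_\nu/E)$, with finitely many factors removed. It is an Euler product over primes of $E_\nu$ of degree at least two over $F$. The Satake parameters of $\Pi$ have absolute value one, and those of $\Pi'$ are $O(q^{1/2-\epsilon})$ for some $\epsilon>0$ by \cite{LRS}. So the product converges absolutely near $s=1$. The denominator has a pole at $s=1$, since its factors do not vanish there \cite{Sha}. Hence so does the numerator, and some constituent of $\Pi'$ is $\Pi\otimes\rho^{-1}$. If $\Pi\otimes\nu^i(\nu^c)^j$ is conjugate self-dual, then $\Pi\simeq\Pi\otimes(\nu\nu^c)^{i+j}$. Ramification at $w$ gives $n\mid i+j$.
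\end{proof}

\subsection{The global data}
Choose any data $\Psi_v$ for $v\in\Sigma_0$. At $v_0$, let $J_{v_0}\subset\GL_n(E_w)$ be the principal congruence subgroup of level $w$, and take
\[
\Psi_{v_0}=\vol(J_{v_0})^{-1}1_{zJ_{v_0}}\otimes1_{\cO_{v_0}^n}.
\]
By \eqref{eq:splitZ}, $Z_{v_0}^\natural(\Psi_{v_0},\xi)\ne0$. Take $\Psi_\infty$ from Proposition~\ref{prop:arch}, the datum $\Psi_{k,m}$ at $p$, and the unit datum elsewhere.

We modify these data using the following result of Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorems 1.4 and 3.6]{BLZZ}. Fix a level which is hyperspecial at $\tT$, and a unitary central character. Suppose that no representation induced from a cuspidal representation of a proper Levi subgroup agrees with $\Pi$ at almost all places of $\tT$. Then there is a finite sum $\varphi=\sum_i\varphi_i\otimes\mathbf t_i$, where the $\varphi_i$ are multipliers and the $\mathbf t_i$ are spherical Hecke operators at $\tT$, with two properties. First, $\varphi(\Pi)=1$. Second, for every Schwartz function $\tilde f$ of this level, $\varphi\star\tilde f$ maps the $L^2$-space into the sum of the cuspidal representations which agree with $\Pi$ at almost all places of $\tT$.

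The hypothesis holds by Lemma~\ref{lem:aux}(ii). Lift the first factors of our data away from $p$ to functions on $G'$ which are finite under $\mathrm U(n)^d$ on the left. Only finitely many central characters of $G'(\A)$ trivial on $\A^\times$ are compatible with these types and with a fixed level. We apply the theorem to each of them and multiply the results; a character which differs from that of $\Pi$ on $\tT$ is simply killed by a central Hecke operator. We do this for the tame level of our data and the \emph{Iwahori} level at $p$, so that $\varphi$ is independent of $k$ and $m$. Put
\[
\mathbf t=\sum_i\varphi_i(\Pi_\infty)\,\mathbf t_i,\qquad\text{so that }\mathbf t(\Pi)=1 .
\]
We are free to multiply $\varphi$ by any Hecke operator at $\tT$ which acts on $\Pi$ by $1$.

\subsection{The two expansions}
Let $\mathcal C_m$ be the set of irreducible characteristic polynomials $a$ of elements of $S(F)$ such that $a\in\mathcal A_m$ and $K_a^+$ is totally real. The fields $K_a$ satisfy the hypotheses of Theorem~\ref{thm:GS}. For $a\in\mathcal C_m$ put $\rho_m(a)=\kappa(\gamma_*)^{-m}\tr W(a)$. Since $\kappa$ is the lowest weight,
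\begin{equation}\label{eq:rho}
\rho_m(a)\in\cO,\qquad\rho_m(a)\equiv\kappa(\gamma_a\gamma_*^{-m})\pmod{p^m}.
\end{equation}
From now on, limits in $m$ are $p$-adic and are taken along the factorials.

\begin{theorem}\label{thm:RTF}
There are elements $\bP$ and $\mathbf Q_a$ of $\cO[\Gamma][1/p]$ with the following properties. The $\mathbf Q_a$ have bounded denominators, and for each $m$ only finitely many with $a\in\mathcal C_m$ are nonzero.
\begin{enumerate}
\item[(i)] The elements $\mathbf G_m=\sum_{a\in\mathcal C_m}\rho_m(a)\mathbf Q_a\mathbf D_{K_a,\xi}$ converge, in a compact module $p^{-M}\mathbf h^{-1}\Lambda$, to a limit $\mathbf G$. For every $\chi$ of finite order with $\bP(\chi)\ne0$, one has $\mathbf G(\chi)=\bP(\chi)A(0,\xi\chi)$.
\item[(ii)] The value $\bP(1)$ is a nonzero multiple of $\prod_{v\mid\infty}Z_v(\Psi_v,1)\prod_{v\in\Sigma_0}Z_v^\natural(\Psi_v,\xi)$.
\item[(iii)] If $\xi=1$, then $\mathbf Q_a(1)$ is the value of $\prod_{v\nmid p\infty}O_a^*$ on $\mathbf t\star\bigotimes_{v\nmid p\infty}\Psi_v$, and
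\[
\cE_0^*\lim_m\sum_{a\in\mathcal C_m}\rho_m(a)\mathbf Q_a(1)L(0,\eta_{K_a})=\bP(1)\,\cE^*L(0,V).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $\chi$, choose $k$ such that $p^k$ is divisible by the $p$-part of the conductor of $\xi\chi$, and let $m\ge2k$. Apply $\varphi$ to the global datum. By linearity we write the result as $f\otimes\Phi$. Define
\[
I_m(s,\chi)=\kappa(\gamma_*)^{-m}\int_{\A^\times H(F)\backslash H(\A)}\Theta_f(h)\,\mathrm E(h,s)\,dh,
\]
where $\mathrm E(h,s)$ is the mirabolic Eisenstein series
\[
\mathrm E(h,s)=\int_{F^\times\backslash\A^\times}\sum_{u\in F^n\setminus0}\Phi(uyh)\,\eta^n(\xi\chi)_s(yh)\,d^\times y .
\]
It is holomorphic at $s=0$, because $\Phi_k(0)=0$.

\emph{The spectral expansion.} The function $f_{k,m}$ lifts to a multiple of $[\bJ_k]t^m[\bJ_k]$, where brackets denote idempotents. Conjugation by powers of $t$ expands the unipotent parts of $\bJ_k$ on either side. For $m\ge2k$ this gives
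\[
[\bJ_k]\,t^m\,[\bJ_k]=[\bJ_k]\,t^{m-k}\,[\mathbf I]\,t^k\,[\bJ_k],
\]
where $\mathbf I$ is the Iwahori subgroup. So the isolating property of $\varphi$ applies to our function, although its level at $p$ is deeper. The resulting operator has finite rank, and its image consists of cusp forms. The function $\Theta_f$ is the period of its kernel in the second variable. By Lemma~\ref{lem:aux}(ii), $\Theta_f$ lies in $\bigoplus_{j\bmod n}\Pi\otimes\omega^j$.

The character $\omega$ is trivial on the support of $f$; at $v_0$ this is because $\nu_w(z^n)=1$. Hence $\Theta_f=\omega\Theta_f$, and the $n$ components of $\Theta_f$ are twists of one another. Since $\omega$ is trivial on $H(\A)$, we obtain $\Theta_f=n\beta(f)$ on $H(\A)$.

Now unfold the Asai integral \cite{Fli}, and use $\varphi(\Pi)=1$ and Proposition~\ref{prop:p}(ii). For $m$ large,
\begin{equation}\label{eq:spec}
I_m(s,\chi)=\alpha_1^m\,P(s,\chi)A(s,\xi\chi)+\sum_{i>1}\alpha_i^mA_i(s,\chi).
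\end{equation}
Each term is a global zeta integral of a cusp form, so it is holomorphic at $s=0$. The function $P$ is a fixed nonzero constant times
\[
(\xi\chi)_s(b_0)\prod_{v\mid\infty}Z_v(\Psi_v,|\cdot|^s)\prod_{v\in\Sigma_0\cup\{v_0\}}Z_v^\natural(\Psi_v,(\xi\chi)_s).
\]
The finite factors are Laurent polynomials in $\chi_s(\varpi_v)$. So $P(0,\chi)$ is the value at $\chi$ of an element of $\cO[\Gamma][1/p]$.

\emph{The geometric expansion.} Write $\Theta_f|_{H(\A)}=\sum_a\Theta_a$, according to the characteristic polynomial of $\gamma=g\bar g^{-1}$. By Lemma~\ref{lem:aux}(i), only irreducible $a$ occur. These $\gamma$ lie in a fixed lattice of $M_n(E)$, and in no proper standard parabolic subgroup. So for $h$ in a Siegel set, every simple root of the toric part of $h$ is $O(\|h^{-1}\gamma h\|)$. As $f$ is a Schwartz function, $\sum_a|\Theta_a|$ is rapidly decreasing. We may therefore integrate term by term, and the resulting sum converges uniformly near $s=0$.

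Every nonzero $u\in F^n$ is cyclic, and $H(F)$ acts simply transitively on the pairs $(\gamma,u)$ with polynomial $a$. For $\operatorname{Re}s>1$, the term of $a$ thus unfolds to the product of the local integrals $O_a$, taken at a global base point. The signs $\eta_v(\Delta)$ have product one. By Proposition~\ref{prop:p}(i), the term vanishes unless $a\in\mathcal A_m$. In that case it is
\[
\pm\kappa(\gamma_*)^{-m}(\xi\chi)_s(b_a)\,(L_\infty L^{(p)})(s,\eta\xi\chi\circ N_{K_a^+/F})\prod_{v\nmid p}O^\natural_{a,v}((\xi\chi)_s),
\]
with $b_a$ independent of $k$ and $\chi$.

The Hecke character here is nontrivial. Indeed, $\chi$ has odd order and $K_a$ is a field, and if $\xi\ne1$ then $\eta\xi\circ N$ is ramified above $p$. Its completed $L$-function is therefore entire. By Proposition~\ref{prop:arch}, the term vanishes at $s=0$ unless $a\in\mathcal C_m$, and $\varphi$ may be replaced by $\mathbf t$ there. Define $\mathbf Q_a(\chi)$ as $\xi\chi(b_a)$ times the value of $\prod_{v\nmid p\infty}O^\natural_{a,v}(\xi\chi)$ on the datum modified by $\mathbf t$. Lemma~\ref{lem:finite}(i) bounds its denominator. For fixed $m$ only finitely many $a\in\mathcal C_m$ occur, since their coefficients are bounded at every place. We obtain
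\[
I_m(0,\chi)=c\,\mathbf G_m(\chi),
\]
with a constant $c\ne0$ independent of $k$, $m$ and $\chi$.

\emph{The limit.} Put $\bP(\chi)=c^{-1}P(0,\chi)$, which gives (ii). By \eqref{eq:rho} and Theorem~\ref{thm:GS}(i), the $\mathbf G_m$ lie in one module $p^{-M}\mathbf h^{-1}\Lambda$. We have $\alpha_1^m\to1$, and $\alpha_i^m\to0$ for $i>1$. So \eqref{eq:spec} shows that $\mathbf G_m(\chi)$ converges for every $\chi$ of finite order. These values determine an element of the compact module, so $\mathbf G_m$ converges. This proves (i).

For $\xi=\chi=1$, each geometric term is $\cE_0(s)$ times a holomorphic function. By the maximum principle, the sum still converges uniformly after division by $\cE_0(s)$. Its value at $s=0$ is then $c\sum_a\rho_m(a)\mathbf Q_a(1)L(0,\eta_{K_a})$. Divide \eqref{eq:spec} by $\cE_0(s)$, take the constant Laurent coefficient, and let $m\to\infty$. This proves (iii).
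\end{proof}

\section{Ordinary families and the trace of a Jacobian}\label{s:5}

In this section we take $\xi=1$ and make one more assumption.
\begin{itemize}
\item[(Unr)] The extension $E/F$ is unramified at all finite places. A place $v\nmid p$ splits in $E$ whenever $\Pi_v$ is ramified, or $v\mid2$, or $q_v\le n$.
\end{itemize}
Then $d$ is even. Let $G$ be the unitary group of $\sum x_i\bar x_i$. It is compact at infinity and reductive over $\cO_F$. We identify $G_p$ with the quasi-split group, with upper triangular Borel subgroup $TN$, and write $N_0$ for the integral points of $N$.

We use Labesse's theorems \cite[Corollaire 5.3 and Th\'eor\`eme 5.4]{Lab}; see also \cite[\S2]{Gue}. Every automorphic representation of $G$ has a conjugate self-dual base change, which is an isobaric sum of discrete representations. It is compatible with local base change at the infinite places, the split places and the unramified inert places. Moreover, $\Pi$ is the base change of a representation $\pi$ which has $G(\cO_v)$-fixed vectors at all inert places.

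\subsection{The Hida family}
Let $J^p=\prod J_v$, where $J_{v_0}$ is as above and $J_v$ has a nonzero fixed vector in $\pi_v$ for split $v\in\Sigma_0$. Take $J_v=G(\cO_v)$ at all other places. In Section~\ref{s:4}, choose $\Psi_v=\vol(J_v)^{-1}1_{J_v}\otimes1_{\cO_v^n}$ for split $v\in\Sigma_0$, and the unit datum for inert $v\in\Sigma_0$. The group $J_{v_0}$ is torsion-free. So compact subgroups of $G_p$ act freely on $X=G(F)\backslash G(\A_f)/J^p$.

Let $I_k\subset G_p$ be the group of integral elements which are upper triangular modulo $p^k$. Let $\mathsf A$ be a local $\cO$-algebra of finite cardinality, and $\kappa_{\mathsf A}:T_0\to\mathsf A^\times$ a character of level $p^k$, extended to $I_k$. Put
\[
M_k(\mathsf A)=\{\phi:X\to\mathsf A\ :\ \phi(yi)=\kappa_{\mathsf A}(i)\phi(y)\text{ for }i\in I_k\}.
\]
This is a finite free $\mathsf A$-module. For dominant $t\in T$ it carries the commuting operators
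\[
U_t\phi(y)=\sum_{x\in N_0/tN_0t^{-1}}\phi(yxt).
\]
We recall the standard facts of Hida theory; see \cite[\S2]{Ger}, whose arguments apply unchanged at inert primes. A power of $U_{\gamma_*}$ maps $M_{k+1}$ into $M_k$, so the ordinary part of $M_k(\mathsf A)$ is independent of $k$. It is free and commutes with base change, and hence extends to profinite $\mathsf A$. If $\kappa'$ is the lowest weight of an algebraic representation $W'$, projection to the lowest weight line identifies the classical ordinary forms of weight $W'$ and level $J^pI_1$ with the ordinary module for $\kappa'^{-1}$. Under this identification $U_t$ is $\kappa'(t)^{-1}[I_1tI_1]$.

Let $\Lambda_T$ be the irreducible component of $\cO[\![T_0]\!]$ through $\kappa^{-1}$. Let $\mathbb T$ be the $\Lambda_T$-algebra of endomorphisms of the ordinary module generated by the $U_t$ and by the spherical operators at split places outside $\Sigma\cup\{v_0\}$. The $U_t$ extend to a character $\boldsymbol\alpha:T\to\mathbb T^\times$.

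\begin{prop}\label{prop:hida}
There is a point $x$ of $\mathbb T$ of weight $\kappa^{-1}$ which agrees with $\Pi$ on $\tT$. At every such point, the central element $z$ at $v_0$ acts trivially on the corresponding classical forms, and $\mathbb T[1/p]$ is \'etale over $\Lambda_T$. The map $\mathcal H\to\Qb^e$ is bijective. In the weight direction $\ell_j$, the logarithmic derivative of $\boldsymbol\alpha$ at $x$ is the homomorphism \eqref{eq:M}.
\end{prop}
\begin{proof}
The representation $\pi_p$ is induced from a regular unitary character, so it is a full principal series. By \eqref{eq:ord} it has an ordinary vector, and this gives a point $x$. By Lemma~\ref{lem:aux}(ii), any such point has base change $\Pi\otimes\omega^j$ for some $j$. Then $z$ acts by $\omega_w(z)^{jn}=1$. Twisting by $\omega$ does not change $V$.

Very regular algebraic weights are Zariski dense in $\Lambda_T$. At such a weight, the principal series containing an ordinary vector is irreducible, by Casselman's criterion, and hence unramified. The Hecke action there is semisimple, so $\mathbb T$ embeds in the product of these classical points. Their Galois representations are crystalline above $p$, by base change and local-global compatibility. Weak admissibility makes them upper triangular at each place $\mathfrak P\mid p$. The diagonal characters are the specializations of characters $\varrho_i:G_{E_{\mathfrak P}}\to\mathbb T^\times$. Explicitly, $\varrho_i$ is the $i$-th component of $t\mapsto\boldsymbol\alpha(t/\sigma(t))$, multiplied by the $(1-i)$-th power of the cyclotomic character. By density we obtain a conjugate self-dual pseudocharacter with values in $\mathbb T$.

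Take a tangent vector at $x$. Since $r$ is irreducible, it defines a conjugate self-dual deformation $r_\epsilon$ of $r\otimes\omega^j$ over $\Qb[\epsilon]$, and thus a class in $H^1(F,V)$. For $g,g_i\in G_{E_{\mathfrak P}}$, the characteristic polynomial of $r_\epsilon(g)$ is $\prod(X-\varrho_i(g))$, and
\[
(r_\epsilon(g_1)-\varrho_1(g_1))\cdots(r_\epsilon(g_n)-\varrho_n(g_n))=0 .
\]
Both statements are identities of traces, and they hold at the dense set of classical points.

We construct a flag as in \cite[\S6.2]{ACC}. The $\varrho_i$ have distinct Hodge--Tate weights at $x$, so some $g_0$ separates them modulo $\epsilon$. Choose a basis of eigenvectors of $r_\epsilon(g_0)$. The images of all the $r_\epsilon(g)-\varrho_n(g)$ span a subrepresentation which contains the first $n-1$ eigenvectors. It is killed by $\prod_{i<n}(r_\epsilon(g_0)-\varrho_i(g_0))$, so it equals their span. By induction $r_\epsilon$ is upper triangular with diagonal $(\varrho_i)$. Our class is therefore nearly ordinary, and its homomorphism on $T$ is $d\log\boldsymbol\alpha$.

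If the tangent vector is zero on $\Lambda_T$, then Lemma~\ref{lem:selmer} shows that the class is zero. So the vector kills all the generators of $\mathbb T$. Hence the map from the completed local ring of $\Lambda_T[1/p]$ to that of $\mathbb T[1/p]$ is onto. It is also injective, because the ordinary module is free over $\Lambda_T$. Finally, the tangent vector above the direction $\ell_j$ gives a class whose homomorphism equals $\ell_j$ on $T_0$. This class lies in $\mathcal H$, which proves the last two assertions.
\end{proof}

There are finitely many points of weight $\kappa^{-1}$. After multiplying $\varphi$ by a Hecke operator at $\tT$, we may assume that $\mathbf t$ kills all those which do not agree with $\Pi$ on $\tT$. View $\mathbf t$ as a Hecke operator on $G$ by base change. Let $f^p$ be its product with translation by $z$, regarded as a function on $J^p\backslash G(\A_f^p)/J^p$. On the ordinary forms of weight $W$, the operator $f^p$ is a projector. Its rank $D$ is positive.

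\subsection{Conjugacy classes}
Let $\gamma\in G(F)$ have polynomial $a\in\mathcal A_m$, and suppose that its adelic class meets the support of $f^p$. By Lemma~\ref{lem:aux}(i), $a\in\mathcal C_m$, and the centralizer of $\gamma$ is $K_a^1$. All elements of $G_p$ with polynomial $a$ are conjugate to $\gamma_a$, since $T$ is maximally split. Let $Y_\gamma$ be the finite set
\[
K_a^1\backslash\{y\in G(\A_f)\ :\ y_p^{-1}\gamma y_p=\gamma_a,\ f^p(y^{-1}\gamma y)\ne0\}/J^pT_0 .
\]
The group $T/T_0$ acts on it by right translation and preserves $f^p(y^{-1}\gamma y)$. Summing over the $G(F)$-classes with polynomial $a$, put
\[
\mathsf n(a)=\sum_\gamma\sum_{y\in Y_\gamma}f^p(y^{-1}\gamma y),\qquad\mathsf w_m(a)=\rho_m(a)\,\mathsf n(a).
\]

\begin{lemma}\label{lem:match}
For $a\in\mathcal C_m$, one has $\mathsf n(a)=c\,\mathbf Q_a(1)L(0,\eta_{K_a})$, with $c\ne0$ independent of $a$ and $m$.
\end{lemma}
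\begin{proof}
Write $K=K_a$. The inner sum is the orbital integral of $f^p$ times the volume of $K^1\backslash K^1(\A_f)$. Since $K/K^+$ is unramified at the finite places, the class number formula shows that this volume is $2^{1-nd}L(0,\eta_K)$.

Over $F$ and over each $F_v$, the classes with polynomial $a$ correspond to the $b\in K^{+\times}/NK^\times$ for which $(K,\tr(bx\bar y))$ is isometric to our hermitian space. As $K^+$ is a field, an adelic family $(b_v)$ comes from a global element exactly when $\prod_v\eta_v(Nb_v)=1$, and that element is unique. The condition is automatic, because $Nb_v$ is the quotient of two global discriminants modulo norms. By the Hasse principle, rational classes therefore correspond bijectively to adelic ones. The sum of the orbital integrals is thus the value of $\prod_{v\nmid p\infty}\SO_a$ on $f^p$. Lemma~\ref{lem:finite}(ii) and (iii) identify it with a fixed multiple of $\mathbf Q_a(1)$.
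\end{proof}

\subsection{The trace formula}
We can now state Theorem~\ref{thmB} precisely.

\begin{theorem}\label{thm:jac}
Assume \textup{(Ord)}, \textup{(Irr)} and \textup{(Unr)}. Then
\[
\lim_m\sum_{a\in\mathcal C_m}\mathsf w_m(a)=D,\qquad\lim_m\sum_{a\in\mathcal C_m}\mathsf w_m(a)\,\cL(K_a)=D\,\cL(V).
\]
\end{theorem}
\begin{proof}
We multiply $f^p$, and hence $D$, by a power of $p$ to make $f^p$ integral.

\emph{A trace for differential forms.} Let $R$ be a commutative ring, and let $M$ be a finite free module over $\mathsf A=R[\epsilon_1,\dots,\epsilon_e]/(\epsilon_1,\dots,\epsilon_e)^2$. After choosing a basis, write each endomorphism as $u=\bar u+\sum_j\epsilon_j\partial_j(u)$. For commuting endomorphisms $u_0,\dots,u_e$, put
\[
\mathcal J(u_0,\dots,u_e)=\sum_{\varsigma\in S_e}\sgn(\varsigma)\,\tr\bigl(\partial_1(u_{\varsigma(1)})\cdots\partial_e(u_{\varsigma(e)})\,\bar u_0\bigr).
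\]
This is independent of the basis. Indeed, the $\partial_j$ are derivations of the commutative algebra $R[u_0,\dots,u_e]$ with values in $\End(M\otimes_{\mathsf A}R)$. A change of basis conjugates them and adds inner derivations. The number $\mathcal J$ is the trace of the Hochschild cocycle $\partial_1\cup\dots\cup\partial_e$, evaluated on the cycle $\sum\sgn(\varsigma)\,u_0\otimes u_{\varsigma(1)}\otimes\dots\otimes u_{\varsigma(e)}$. So it depends only on the cohomology classes of the $\partial_j$. In particular, $\mathcal J$ is additive in direct sums. If $u_1,\dots,u_e$ are scalars, it equals $\tr(\bar u_0)\det(\partial_ju_i)$.

Choose dominant $t_1,\dots,t_e\in T$, whose entries at each place are powers of $p$, such that $\Delta_0=\det(o_j(t_i))\ne0$. Then $\ell(t_i)=0$. For large $m$, write $\gamma_*^m=t_0t_1\cdots t_e$ with $t_0$ strictly dominant. Fix $k$, and take
\[
R=\cO/p^k,\qquad\kappa_{\mathsf A}=\kappa^{-1}\cdot\Bigl(1+\sum_j\epsilon_j\ell_j\Bigr),\qquad M=M_k(\mathsf A).
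\]
We compute $\mathcal J=\mathcal J(f^pU_{t_0},U_{t_1},\dots,U_{t_e})$ in two ways, for $m$ a large factorial.

\emph{The spectral side.} The operator $U_{t_0}$ kills the non-ordinary part of $M$. The ordinary part is the reduction of the corresponding module with $R=\cO$, and there we may invert $p$ and decompose according to the points of $\mathbb T$. Only the points of Proposition~\ref{prop:hida} survive $f^p$. On their generalized eigenspaces, $U_{t_i}$ is the scalar
\[
\boldsymbol\alpha(t_i)(x)\Bigl(1+\sum_j\epsilon_j\,(\mathsf M\,o(t_i))_j\Bigr).
\]
So the ordinary part contributes $\det(\mathsf M)\,\Delta_0\,\tr(f^pU_{\gamma_*}^m)$. Since $U_{\gamma_*}^m$ tends to the ordinary projector, in $R$ we have
\begin{equation}\label{eq:Jspec}
\tr(f^pU_{\gamma_*}^m\mid M_k(R))=D,\qquad\mathcal J=\Delta_0\,D\,\cL(V).
\end{equation}

\emph{The geometric side.} Since $I_k$ acts freely, there is a function $\mathsf b:X\to R^e$ with $\mathsf b(yi)=\mathsf b(y)+\ell(i)$, where $\ell(i)$ is computed on the diagonal part of $i\in I_k$. Multiplication by $1+\sum\epsilon_j\mathsf b_j$ identifies $M_k(R)\otimes\mathsf A$ with $M$. Put $c_j(y,s)=\mathsf b_j(ys)-\mathsf b_j(y)$. In this trivialization,
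\[
\partial_j(U_t)\phi(y)=\sum_{x\in N_0/tN_0t^{-1}}c_j(yx,t)\,\phi(yxt).
\]
The operator indexed by $\varsigma$ in the definition of $\mathcal J$ therefore sends $\phi$ to
\[
y\longmapsto\sum_{x\in N_0/\gamma_*^mN_0\gamma_*^{-m}}c_\varsigma(yx)\,(f^p\phi)(yx\gamma_*^m),\qquad
c_\varsigma(y)=\prod_{j=1}^ec_j\bigl(yt_{\varsigma(1)}\cdots t_{\varsigma(j-1)},\,t_{\varsigma(j)}\bigr).
\]
Its trace is a sum over the pairs $(\gamma,y)\in G(F)\times G(\A_f)/J^pI_k$, modulo $G(F)$, such that $y_p^{-1}\gamma y_p\in I_k\gamma_*^mI_k$. By Lemma~\ref{lem:conj} we can choose $y_p$, uniquely modulo $T_0$, so that $y_p^{-1}\gamma y_p=\gamma_a$. With this representative the pair arises from $x=1$, and $\phi$ contributes the factor $\kappa(\gamma_a\gamma_*^{-m})$. Using \eqref{eq:rho}, we get
\begin{equation}\label{eq:Jgeom}
\mathcal J=\sum_{a\in\mathcal C_m}\rho_m(a)\sum_\gamma\sum_{y\in Y_\gamma}f^p(y^{-1}\gamma y)\sum_\varsigma\sgn(\varsigma)\,c_\varsigma(y).
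\end{equation}
The same calculation without derivations gives $\tr(f^pU_{\gamma_*}^m\mid M_k(R))=\sum_a\mathsf w_m(a)$. With \eqref{eq:Jspec}, this proves the first limit.

\emph{The Gross regulator.} Let $L$ be the free abelian group generated by $t_1,\dots,t_e$. Consider the $L$-orbit of a point $y\in Y_\gamma$, with stabilizer $L_y$. The $c_j$ are one-cocycles of $L$ with values in the functions on this orbit. The sum of $\sum_\varsigma\sgn(\varsigma)c_\varsigma$ over the orbit is obtained by evaluating $c_1\cup\dots\cup c_e$ on the fundamental class of $L$ and adding the values. By Shapiro's lemma it equals
\[
\det\bigl(c_j(y,s_i)\bigr),
\]
where $s_1,\dots,s_e$ is a positively oriented basis of $L_y$.

For $s\in L_y$ there is $u\in K_a^1$ which fixes $y^pJ^p$ and satisfies $y_p^{-1}uy_p=st'$, with $t'\in T_0$. Thus $u$ is a $p$-unit, with $o(u)=o(s)$ and $\ell(u)=\ell(t')$. Since $\mathsf b$ is invariant under $G(F)$, we have $\mathsf b(y)=\mathsf b(uy)=\mathsf b(ys)+\ell(t')$. Hence
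\[
c(y,s)=-\ell(u)=-R_{K_a}\,o(s).
\]
The determinant is therefore the reduction of the $p$-adic integer
\[
\cL(K_a)\det(o_j(s_i))=\cL(K_a)\,[L:L_y]\,\Delta_0 .
\]
Since $[L:L_y]$ is the size of the orbit, \eqref{eq:Jgeom} says that $\mathcal J$ is the reduction of $\Delta_0\sum_a\mathsf w_m(a)\cL(K_a)$. Compare this with \eqref{eq:Jspec}. As $k$ is arbitrary and $\Delta_0\ne0$, the second limit follows.
\end{proof}

\section{The exceptional zero formula}\label{s:6}

A nonzero element of $\Lambda$ has finitely many zeros. This gives the uniqueness in Theorem~\ref{thmA}. It also shows that, whenever $\bP(1)\ne0$ in Theorem~\ref{thm:RTF}, the quotient $\bL_\xi=\mathbf G/\bP$ is regular at the trivial character, and that
\begin{equation}\label{eq:interp}
\bL_\xi(\chi)=A(0,\xi\chi)\qquad\text{for }\chi=1\text{ and for almost all }\chi\text{ of finite order}.
\end{equation}

\subsection{The unramified case}\label{ss:unr}
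Assume (Unr), and use the data of Section~\ref{s:5}. By Lemma~\ref{lem:match}, Theorem~\ref{thm:RTF}(iii) and the first limit in Theorem~\ref{thm:jac},
\[
\bP(1)\,\cE^*L(0,V)=c^{-1}\cE_0^*\,D\ne0 .
\]
So $\bP(1)\ne0$, and we take $\bL=\mathbf G/\bP$. By Theorem~\ref{thm:RTF}(ii), we have also shown that
\begin{equation}\label{eq:archnv}
Z_v(\Psi_v,1)\ne0\qquad\text{for every }v\mid\infty .
\end{equation}

Theorem~\ref{thm:GS}(ii) and Lemma~\ref{lem:match} give
\[
\mathbf G_m\langle s\rangle=c^{-1}\cE_0^*\Bigl(\sum_{a\in\mathcal C_m}\mathsf w_m(a)\,\cL(K_a)\Bigr)s^e+O(s^{e+1}).
\]
Each Taylor coefficient at $s=0$ is a continuous function on $p^{-M}\mathbf h^{-1}\Lambda$. The second limit in Theorem~\ref{thm:jac} therefore yields
\[
\mathbf G\langle s\rangle=c^{-1}\cE_0^*\,D\,\cL(V)\,s^e+O(s^{e+1})=\bP(1)\,\cL(V)\,\cE^*L(0,V)\,s^e+O(s^{e+1}).
\]
Dividing by $\bP\langle s\rangle$ proves Theorem~\ref{thmA} under (Unr).

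\subsection{The general case}
Call a finite place $v\nmid p$ \emph{bad} if $E$ or $\Pi$ is ramified there, or $v\mid2$, or $q_v\le n$. By weak approximation there is a totally real quadratic extension $F'/F$ with three properties:
\begin{itemize}
\item it is ramified at every $\p\mid p$;
\item $F'\otimes F_v\simeq E_v$ at every bad place which does not split in $E$;
\item it is ramified at some place $v\nmid p$ which is not bad.
\end{itemize}
Let $\xi$ be its quadratic character, and put $E'=EF'$. By the last property, restriction to $E'(\zeta_{p^\infty})$ does not change the image of $r|_{G_{E(\zeta_{p^\infty})}}$. So the base change $\Pi'$ of $\Pi$ is cuspidal, and it satisfies (Ord), (Irr) and (Unr) over $E'/F'$. Each $\p$ has one prime above it in $F'$, with the same splitting behaviour, so $e$ is unchanged. We use primes for the objects attached to $\Pi'$.

Restriction embeds $\mathcal H$ in $\mathcal H'$ and preserves the coefficients of the $\ell_j$ and $o_j$, because these are defined through norms to $\Q_p$. The group $\Gal(F'/F)$ fixes these coefficients, so it acts trivially on $\mathcal H'\simeq\Qb^e$. Hence $\mathcal H=\mathcal H'$. This proves that $\mathcal H\to\Qb^e$ is bijective, and that $\cL(V')=\cL(V)$.

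The representations $\Pi'$ and $\Pi$ have the same archimedean components. The nonvanishing in \eqref{eq:archnv} depends only on such a component, so it holds for $\Pi$. Now apply Theorem~\ref{thm:RTF} over $F$, for the trivial character and for $\xi$. At $v\in\Sigma_0$ the map $\beta_v$ is onto, so in each case we can choose $\Psi_v$ with nonzero normalized zeta integral at $s=0$. Then $\bP(1)\ne0$, and we obtain elements $\bL=\bL_1$ and $\bL_\xi$ satisfying \eqref{eq:interp}.

Use the additive character $\psi\circ\tr_{F'/F}$ over $F'$. Inductivity of local factors gives
\[
A'(s,\chi)=\lambda\,A(s,\chi)\,A(s,\xi\chi),
\]
where $\lambda\ne0$ is independent of $s$ and $\chi$. Hence $\bL'=\lambda\,\bL\,\bL_\xi$, by uniqueness. Both $A'(s,1)$ and $A(s,1)$ vanish to order exactly $e$. It follows that $\bL_\xi(1)=A(0,\xi)$ is nonzero, and that
\[
\cE'^*L(0,V')=\lambda\,\cE^*L(0,V)\,A(0,\xi).
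\]
Dividing the formula of Section~\ref{ss:unr} for $\Pi'$ by $\lambda\,\bL_\xi\langle s\rangle$ gives
\[
\bL\langle s\rangle=\cL(V)\,\cE^*L(0,V)\,s^e+O(s^{e+1}).
\]
This completes the proof of Theorem~\ref{thmA}.\qed

\subsection{Self-dual representations}
We finally prove Corollary~\ref{corC}. Let $\Pi$ be the base change of $\Pi_0$ to $E$. By the choice of $E$, it is cuspidal and satisfies (Ord) and (Irr). Since $\As(r_0|_{G_E})=\Sym^2r_0\oplus(\wedge^2r_0\otimes\eta)$, we have
\[
V=\g\oplus(\g'\otimes\eta),
\]
and Theorem~\ref{thmA} applies to this sum.

Self-duality shows that the product of the $i$-th and $(n+1-i)$-th diagonal characters of $r_0|_{G_{F_\p}}$ is $\Qb(1-n)$. So $G_{F_\p}$ acts trivially on $V_\p^0\cap\g$, which has dimension $\lfloor n/2\rfloor$. It acts on the complement through $\eta_\p\ne1$. Thus all the exceptional zeros, and all the homomorphisms $\ell_j$ and $o_j$, belong to $\g$. By Lemma~\ref{lem:selmer} we have $\mathcal H\subset H^1(F,\g)$, and hence $\cL(V)=\cL(\g)$.

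Neither $L(s,\g)$ nor $L(s,\g'\otimes\eta)$ vanishes at $s=1$ \cite{Sha}, and their product is finite there. So both are finite and nonzero at $s=1$, and also at $s=0$ by the functional equation. The modified Euler factor of $\g'\otimes\eta$ is nonzero at $s=0$. Under the hypothesis of the corollary, its $p$-adic $L$-function is therefore nonzero at the trivial character. Dividing $\bL$ by this function gives the $p$-adic $L$-function of $\g$, and dividing the formula of Theorem~\ref{thmA} gives its leading term.\qed

\end{document}
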